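\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{st}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{num}{}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\BG}[1]{B\overline{\Gamma}_{#1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\BD}{B\overline{\mathrm{Diff}}_c}

\begin{document}

\title{Stable vanishing of the homotopy groups of Haefliger's classifying spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Smooth foliations of codimension $q$ with trivialized normal bundle are classified by Haefliger's space $\BG{q}$ \cite{Ha}. The real cohomology of Haefliger's spaces has explicit models, such as the \v{C}ech--De Rham complex of Crainic and Moerdijk \cite{CM}, in which one can write down the secondary classes coming from Gelfand--Fuks cohomology. The cochains of such a model depend on the holonomy in an arbitrary way, and a central question of the subject is how much of $\BG{q}$ the secondary classes account for. Many constructions show that the homotopy groups of $\BG{q}$ are large (see \cite{Th1,Hu1,KMM}). Results in the opposite direction concern low degrees, the basic one being that $\BG{q}$ is $(q+1)$-connected \cite{Ha,Ma,Th2}.

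One prediction of Gelfand--Fuks theory involves all degrees at once. Adding trivial transverse directions to a foliation gives the stabilization map
\[ \sigma:\BG{q}\longrightarrow \BG{N}\qquad (N\geq q). \]
Some secondary classes survive stabilization, but all of them are gone when $N=2q$ (Section \ref{secondary}). If the homotopy groups are governed by the secondary classes, they too should disappear in a codimension that depends only on $q$. Connectivity shows only that $\pi_n$ disappears once $N\geq n-1$, and I know of no earlier bound independent of $n$, even for $q=1$.

The aim of this paper is to prove such a bound. We show (Theorem \ref{vanishing}) that
\[ \Omega\sigma:\ \Omega\BG{q}\longrightarrow\Omega\BG{q(q+3)/2}\quad\mbox{is null-homotopic.} \]
In codimension one this is the predicted statement, and it is optimal: {\it the map $\BG{1}\to\BG{2}$ is zero on every homotopy group}. The theorem applies to all homotopy classes, whether they are detected by continuous invariants, by discontinuous ones, or only by torsion.

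It has several concrete consequences. The groups $\pi_n(B\Gamma_q)$, which are often uncountable, have finitely generated image in codimension $q(q+3)/2$ (Corollary \ref{unframed}). Two foliations of a sphere with homotopic plane fields become concordant after multiplication by a torus whose dimension depends only on $q$ (Corollary \ref{spheres}). The inclusion of discrete groups $\Diff_c(\R)\to\Diff_c(\R\times S^1)$ is zero on homology in all positive degrees (Corollary \ref{groups}).

All this comes from one explicit concordance, valid over any base space (Theorem \ref{absorption}): the structure induced by a foliation on its bundle of transverse flags absorbs a second copy of the foliation. To construct it, we let the holonomy act on a flag and on a second point close to the foot of the flag. In suitable monomial coordinates, the holonomy multiplies each coordinate of the second point by a positive function. A flat change of variables then joins this action to the trivial one.

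The ingredients are familiar. Passing to flags is the splitting principle. The action on pairs of points, completed along the diagonal, occurs in the study of actions of one-dimensional groups on surfaces \cite{Mi}. The flat change of variables is a standard device for gluing smooth actions \cite{Ts,Pa}.

The results have the following limits. For $q\geq2$ our bound is larger than the predicted $2q$. We do not show that $\sigma$ itself is null-homotopic, although Corollaries \ref{homology} and \ref{category} give substitutes. Finally, we do not settle the other half of the comparison with Gelfand--Fuks theory, the linear independence of the secondary classes.

\section{Framed Haefliger structures}\label{framed}

We first fix the language, following \cite{Ha}. Diffeomorphisms are of class $C^\infty$, and base spaces are CW-complexes.

\begin{num}{\bf Haefliger structures. }\rm
Let $\Gamma_q$ be the \'etale groupoid of germs of diffeomorphisms of $\R^q$. A Haefliger structure $\F$ of codimension $q$ on $X$ is given by an open cover $\{U_i\}$ and continuous maps
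\[ f_i:U_i\to\R^q,\qquad \gamma_{ij}:U_i\cap U_j\to\Gamma_q , \]
where $\gamma_{ij}(x)$ is a germ taking $f_j(x)$ to $f_i(x)$ and $\gamma_{ij}\gamma_{jk}=\gamma_{ik}$. As usual, $\R^q$ may be replaced by any $q$-manifold. A {\it framing} is a trivialization of the normal bundle, that is, a family of continuous maps $A_i:U_i\to GL_q(\R)$ with $A_i=D\gamma_{ij}\,A_j$.

Two framed structures are {\it concordant}, written $\F\sim\F'$, if they are the two ends of a framed structure on $X\times[0,1]$. Concordance classes correspond to homotopy classes of maps from $X$ to $\BG{q}$, the homotopy fiber of $B\Gamma_q\to BO(q)$. We replace $\BG{q}$ by a CW-model. It is $(q+1)$-connected \cite{Ha,Ma,Th2}; in particular, there is no difference between free and based homotopy classes of maps into it.
\end{num}

\begin{num}\label{sums}{\bf Sums. }\rm
Taking products of charts, germs and framings defines the sum $\F'\oplus\F$ of two framed structures on $X$. It is classified by a map
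\[ \mu:\BG{m}\times\BG{q}\longrightarrow\BG{m+q}. \]
Let $\eps^r$ be the trivial structure, with one constant chart and the standard framing. The stabilization $\sigma$ classifies $\F\mapsto\F\oplus\eps^r$.

Write $\F\cdot C$ for the result of changing the framing by a constant matrix $C$. If $\det C>0$, then $\F\cdot C\sim\F$. If $\F$ has a summand $\eps^1$, this holds for every invertible $C$, because the reflection of $\R$ is an isomorphism between $\eps^1$ and $\eps^1\cdot(-1)$. In particular $\eps^m\oplus\F\sim\F\oplus\eps^m$, so the restriction of $\mu$ to $\{*\}\times\BG{q}$ is homotopic to $\sigma$.
\end{num}

\begin{num}\label{graphs}{\bf Graphs. }\rm
Let $Z$ be a manifold. A {\it transverse structure} on an open subset of $X\times Z$ is a Haefliger structure of codimension $\dim Z$ whose charts $F_i(x,z)$ are local diffeomorphisms in $z$, with all $z$-derivatives continuous in $(x,z)$.

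Let $\theta$ be a continuous map from $X$ to the frame bundle of $Z$, such that the graph of the underlying map $X\to Z$ lies in this open set. Restricting a transverse structure $\mathcal H$ to the graph gives a structure $\theta^*\mathcal H$ on $X$, framed by the images of $\theta$ under $D_zF_i$. A homotopy of $\theta$ within the open set gives a concordance.

We will specify transverse structures by the germs of their charts and transition functions along $X\times\{z_0\}$, for a locally finite cover of $X$. By paracompactness, such data extend to a neighborhood of $X\times\{z_0\}$.

Every framed structure $\F$ is obtained from a transverse structure near $X\times\{0\}\subset X\times\R^q$ by restriction along the standard frame at $0$. This is Haefliger's graph construction. Explicitly, choose a partition of unity $\{\rho_j\}$ subordinate to the cover. For $x\in U_i$ and $y$ near $f_i(x)$, put
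\[ \psi_{i,x}(y)=\sum_j\rho_j(x)\,A_j(x)^{-1}\bigl(\gamma_{ji}(x)(y)-f_j(x)\bigr). \]
This germ takes $f_i(x)$ to $0$, has derivative $A_i(x)^{-1}$ there, and satisfies $\psi_{j,x}\circ\gamma_{ji}(x)=\psi_{i,x}$. The charts of the graph are $F_i(x,\cdot)=\psi_{i,x}^{-1}$.
\end{num}

\section{The flag structure and the vanishing theorem}\label{main}

From now on we put
\[ m=\frac{q(q+1)}{2},\qquad N=q+m=\frac{q(q+3)}{2}. \]

\begin{num}\label{flags}{\bf The flag structure. }\rm
Let $E=\R^q\times O(q)$, a manifold of dimension $m$. We think of $\xi=(a,O)\in E$ as the oriented flag at $a$ spanned by the successive columns of $O$. For a diffeomorphism $g$ defined near $a$ there is a unique decomposition
\begin{equation}\label{QR}
Dg_a\,O=O'\,T,
\end{equation}
with $O'$ orthogonal and $T$ upper triangular with positive diagonal. Put $\hat g(a,O)=(g(a),O')$. By uniqueness, $\widehat{g'g}=\hat g'\hat g$.

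Let $\F$ be a framed structure with graph $(F_i,\gamma_{ij})$, and let $\xi_0=(0,1)\in E$. Applying $g\mapsto\hat g$ to the maps $F_i(x,\cdot)$ and to the germs $\gamma_{ij}$ gives a transverse structure $(\hat F_i,\hat\gamma_{ij})$ near $X\times\{\xi_0\}\subset X\times E$. Its restriction along a fixed frame at $\xi_0$ is a framed structure of codimension $m$ on $X$. We call it the {\it flag structure} of $\F$ and denote it by $\hat\F$.
\end{num}

\begin{st}[Absorption]\label{absorption}
For every framed Haefliger structure $\F$ of codimension $q$ on any CW-complex,
\[ \hat\F\oplus\F\ \sim\ \hat\F\oplus\eps^q . \]
\end{st}

We postpone the proof to Section \ref{flattening}. Over a suspension the summand $\hat\F$ can be cancelled, and this gives our main result.

\begin{st}[Vanishing]\label{vanishing}
The map $\Omega\sigma:\Omega\BG{q}\to\Omega\BG{N}$ is null-homotopic. In particular
\[ \sigma_*:\pi_n(\BG{q})\longrightarrow\pi_n(\BG{q(q+3)/2}) \]
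is zero for every $n$, and $\pi_n(\BG{1})\to\pi_n(\BG{2})$ is zero for every $n$.
\end{st}

{\it Proof:} Let $X$ be a suspension, and let $f:X\to\BG{q}$ classify $\F$. Let $h:X\to\BG{m}$ classify $\hat\F$; we may take both maps to be based. In the group
\[ [X,\BG{m}\times\BG{q}]=[X,\BG{m}]\times[X,\BG{q}] \]
we have $(h,f)=(h,*)\cdot(*,f)$. Applying $\mu$ and using \ref{sums}, we obtain
\[ [\hat\F\oplus\F]=[\hat\F\oplus\eps^q]\cdot[\sigma f]\qquad\mbox{in the group }[X,\BG{N}]. \]
By Theorem \ref{absorption}, $[\sigma f]$ is trivial. Now take $X=\Sigma\Omega\BG{q}$ and let $f$ be the evaluation map. Then $\sigma f$ is adjoint to $\Omega\sigma$. \ \ $\Box$

\begin{cor}\label{unframed}
Let $n\geq2$. An element of $\pi_n(B\Gamma_q)$ with trivial normal bundle becomes zero in $\pi_n(B\Gamma_N)$. Hence the image of $\pi_n(B\Gamma_q)\to\pi_n(B\Gamma_N)$ is finitely generated, and it is finite if $n>2q$.
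\end{cor}

{\it Proof:} Such an element comes from $\pi_n(\BG{q})$. The image is therefore a quotient of a subgroup of $\pi_n(BO(q))$. The latter group is finitely generated, and finite for $n>2q$. \ \ $\Box$\\

On other spaces, the cost of cancelling $\hat\F$ is controlled by cup products. It does not depend on the dimension.

\begin{cor}\label{homology}
Let $X$ be connected, let $k$ be a field, and suppose that every product of $c+1$ classes of positive degree vanishes in $H^*(X;k)$. Then, for every framed structure $\F$ of codimension $q$ on $X$, the map $X\to\BG{q+cm}$ classifying $\F\oplus\eps^{cm}$ is zero on reduced homology with coefficients in $k$.
\end{cor}

{\it Proof:} Let $\bar\Delta$ be the reduced diagonal of $\tilde H=\tilde H_*(X;k)$, and let $C_j$ be the kernel of its iterate $\tilde H\to\tilde H^{\otimes(j+1)}$. Then $C_0=0$ and $\bar\Delta C_j\subset\tilde H\otimes C_{j-1}$, and the hypothesis says that $C_c=\tilde H$. Let $f_j$ classify $\F\oplus\eps^{jm}$ and let $h$ classify $\hat\F$. We prove by induction that $(f_j)_*C_j=0$.

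By Theorem \ref{absorption}, $\mu\circ(h,f_{j-1})\simeq\mu\circ(h,*)$. Evaluate both maps on $z\in C_j$. By induction, the terms coming from $\bar\Delta z$ vanish, and we are left with
\[ \mu_*\bigl(h_*z\otimes1+1\otimes(f_{j-1})_*z\bigr)=\mu_*(h_*z\otimes1). \]
Thus $(f_j)_*z=\mu_*(1\otimes(f_{j-1})_*z)=0$. \ \ $\Box$

\begin{cor}\label{category}
For all $q$ and $c$ there is an integer $r$ such that $\F\oplus\eps^r\sim\eps^{q+r}$ for every framed structure $\F$ of codimension $q$ on every space of Lusternik--Schnirelmann category at most $c$.
\end{cor}

{\it Proof:} By Ganea's theorem, such a space is a homotopy retract of a space $X_c$ obtained from a point $X_0$ by $c$ mapping cones $X_{j+1}=X_j\cup CA_j$. A map on $X_{j+1}$ which is null-homotopic on $X_j$ factors up to homotopy through $\Sigma A_j$. It is therefore killed by one further application of Theorem \ref{vanishing}. So $c$ applications suffice. \ \ $\Box$

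\section{Flattening along the diagonal}\label{flattening}

This section contains the proof of Theorem \ref{absorption}. The sum $\hat\F\oplus\F$ comes from the action $\hat g\times g$ on $E\times\R^q$. We construct a single smooth action which agrees with this one on one open set, and with $\hat g\times\mathrm{id}$ on another.

\begin{num}{\bf Coordinates near the diagonal. }\rm
Write a point of $E\times\R^q$ as $(a,O,a+Ov)$, and put $\xi=(a,O)$. In the coordinates $(\xi,v)$, the map $\hat g\times g$ is
\[ (\xi,v)\longmapsto(\hat g\xi,\,G(\xi,v)),\qquad G(\xi,v)=O'^{-1}\bigl(g(a+Ov)-g(a)\bigr). \]
By (\ref{QR}), its $v$-derivative at $v=0$ is the triangular matrix $T=T(\xi)$. Taylor's formula with integral remainder gives smooth functions $B_{ikl}$ with
\begin{equation}\label{taylor}
G_i(\xi,v)=T_{ii}v_i+\sum_{j>i}T_{ij}v_j+\sum_{k,l}B_{ikl}(\xi,v)\,v_kv_l .
\end{equation}
\end{num}

\begin{num}{\bf A monomial chart. }\rm
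We look at the region $v_1^2\ll v_q\ll\dots\ll v_1$, where the first term of (\ref{taylor}) dominates. Define $v=\beta(r)$ by
\[ v_i=(r_1\cdots r_q)(r_1\cdots r_{i-1}). \]
This restricts to a diffeomorphism of the open positive orthant, with inverse
\begin{equation}\label{inverse}
r_i=v_{i+1}/v_i\quad(i<q),\qquad r_q=v_1^2/v_q .
\end{equation}
The quotients
\[ \frac{v_j}{v_i}=r_i\cdots r_{j-1}\quad(j>i),\qquad
\frac{v_kv_l}{v_i}=\frac{v_k}{v_1}\cdot\frac{v_l}{v_1}\cdot\frac{v_q}{v_i}\cdot r_q \]
are monomials of positive degree in $r$. Substituting them in (\ref{taylor}), we find
\[ G_i(\xi,\beta(r))=\beta(r)_i\;u_i(\xi,r), \]
where $u_i$ is smooth near $r=0$ and $u_i(\xi,0)=T_{ii}>0$. Put
\[ c^g_i=\log(u_{i+1}/u_i)\quad(i<q),\qquad c^g_q=\log(u_1^2/u_q). \]
These functions are smooth near $r=0$. Write $re^c$ for the vector $(r_ie^{c_i})_i$. By (\ref{inverse}), for small $r$ in the open orthant,
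\begin{equation}\label{mult}
G(\xi,\beta(r))=\beta\bigl(re^{c^g(\xi,r)}\bigr).
\end{equation}
Since $\beta$ is injective there, composing two diffeomorphisms gives
\begin{equation}\label{cocycle}
c^{g'g}(\xi,r)=c^g(\xi,r)+c^{g'}\bigl(\hat g\xi,\,re^{c^g(\xi,r)}\bigr).
\end{equation}
By continuity, (\ref{cocycle}) also holds for small $r$ in the closed orthant.
\end{num}

\begin{num}{\bf A flat coordinate. }\rm
For $s>0$ put
\[ \phi(s)=\exp(-e^{1/s}),\qquad \lambda(s,c)=\frac{s}{1+s\log(1-c\,e^{-1/s})}, \]
and for $s\leq0$ put $\phi(s)=0$ and $\lambda(s,c)=s$. The function $\phi$ is smooth, and it maps $(0,\infty)$ diffeomorphically onto $(0,1/e)$. The function $\lambda$ is smooth near $\{0\}\times\R$, since the extension of $e^{-1/s}$ by zero is smooth. Moreover $\lambda(s,c)-s$ vanishes to infinite order along $s=0$. For small $s>0$ we have $e^{1/\lambda(s,c)}=e^{1/s}-c$. Hence, for small $s$ of either sign,
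\begin{equation}\label{flow}
\phi(\lambda(s,c))=\phi(s)e^c,\qquad \lambda(\lambda(s,c),c')=\lambda(s,c+c').
\end{equation}
For $s\in\R^q$, we apply $\phi$ and $\lambda$ coordinatewise. Define
\begin{equation}\label{tilde}
\tilde g(\xi,s)=\Bigl(\hat g\xi,\ \lambda\bigl(s,\,c^g(\xi,\phi(s))\bigr)\Bigr)
\end{equation}
for $s$ near $0$, and consider the open embedding
\[ \Theta:E\times(0,\infty)^q\longrightarrow E\times\R^q,\qquad \Theta(a,O,s)=\bigl(a,\,O,\,a+O\beta(\phi(s))\bigr). \]
\end{num}

\begin{lem}\label{key}
Let $g$ be a diffeomorphism defined near $a$, and let $\xi=(a,O)$. In a neighborhood of $(\xi,0)$ the following hold.
\begin{enumerate}[(i)]
\item $\tilde g$ is a diffeomorphism taking $(\xi,0)$ to $(\hat g\xi,0)$. Its germ depends only on the germ of $g$, and it varies continuously with $g$ in the $C^\infty$-topology.
\item $\widetilde{g'g}=\tilde g'\,\tilde g$.
\item $\tilde g=\hat g\times\mathrm{id}$ where all $s_i<0$.
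\item $\Theta\circ\tilde g=(\hat g\times g)\circ\Theta$ where all $s_i>0$.
\end{enumerate}
\end{lem}

{\it Proof:} Along $s=0$ the derivative of $\tilde g$ is $D\hat g\times\mathrm{id}$, so $\tilde g$ is a local diffeomorphism there. The rest of (i), as well as (iii), can be read off from the formulas.

Put $r=\phi(s)$, a point of the closed orthant, and let $s'$ be the second component of $\tilde g(\xi,s)$. By (\ref{flow}), $\phi(s')=re^{c^g(\xi,r)}$. Together with (\ref{mult}) this proves (iv). It also shows that the second component of $\tilde g'\tilde g(\xi,s)$ is
\[ \lambda\Bigl(\lambda\bigl(s,c^g(\xi,r)\bigr),\ c^{g'}\bigl(\hat g\xi,re^{c^g(\xi,r)}\bigr)\Bigr). \]
By (\ref{flow}) and (\ref{cocycle}) this equals $\lambda(s,c^{g'g}(\xi,r))$, which proves (ii). \ \ $\Box$\\

{\it Proof of Theorem \ref{absorption}:} Let $(F_i,\gamma_{ij})$ be the graph of $\F$, for a locally finite cover. It gives two transverse structures near $X\times\{(\xi_0,0)\}$ in $X\times E\times\R^q$.

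The first, $\mathcal P$, has charts $(\hat F_i(x,\xi),F_i(x,b))$ and transition functions $\hat\gamma_{ij}\times\gamma_{ij}$. Its restriction along the constant product frame at $(\xi_0,0)$ is $\hat\F\oplus\F$.

The second, $\mathcal H$, is obtained by applying $g\mapsto\tilde g$ to the maps $F_i(x,\cdot)$ and to the germs $\gamma_{ij}$. It is a transverse structure by parts (i) and (ii) of Lemma \ref{key}. By local finiteness, we can shrink its domain so that parts (iii) and (iv) hold there for all the charts and transition functions. Then:
\begin{enumerate}[(a)]
\item where all $s_i<0$, the structure $\mathcal H$ has charts $(\hat F_i(x,\xi),s)$ and transition functions $\hat\gamma_{ij}\times\mathrm{id}$;
\item where all $s_i>0$, it is isomorphic to the pull-back of $\mathcal P$ along $\mathrm{id}_X\times\Theta$.
\end{enumerate}

Let $\mathbf 1=(1,\dots,1)$. Choose a continuous function $\delta:X\to(0,\infty)$ such that $(x,\xi_0,t\mathbf 1)$ lies in the domain of $\mathcal H$ for $|t|\leq\delta(x)$. For $-1\leq\tau\leq1$, let $\theta_\tau(x)$ be the product frame at $(\xi_0,\tau\delta(x)\mathbf 1)$, made of the fixed frame at $\xi_0$ and the vectors $\partial/\partial s_i$. This homotopy gives
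\[ \theta_{-1}^*\mathcal H\ \sim\ \theta_{1}^*\mathcal H . \]

By (a), $\theta_{-1}^*\mathcal H$ is the sum of $\hat\F$ and the structure with the single chart $x\mapsto-\delta(x)\mathbf 1$ and the standard framing. Contracting this chart to $0$, we get $\theta_{-1}^*\mathcal H\sim\hat\F\oplus\eps^q$.

By (b), $\theta_1^*\mathcal H$ is the restriction of $\mathcal P$ along $D\Theta(\theta_1)$. This frame is based at the point $(\xi_0,b(\delta(x)))$, where $b(t)=\beta(\phi(t\mathbf 1))$. Relative to the product frame it is given by a matrix $C(\delta(x))$, where $C:(0,\infty)\to GL_N(\R)$ is continuous. Move the base point to $(\xi_0,0)$ along the curve $b(t)$, $\delta(x)\geq t\geq0$, keeping the matrix fixed. This stays in the domain of $\mathcal P$. Then deform $C(\delta(x))$ to the constant matrix $C(1)$. We obtain $\theta_1^*\mathcal H\sim(\hat\F\oplus\F)\cdot C(1)$.

Consequently
\[ \hat\F\oplus\F\ \sim\ (\hat\F\oplus\eps^q)\cdot C(1)^{-1}\ \sim\ \hat\F\oplus\eps^q, \]
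where the last step is \ref{sums}. \ \ $\Box$

\section{Explicit formulas in codimension one}

For $q=1$ the construction can be written in one line.

\begin{num}{\bf The concordance. }\rm
A flag is now just an orientation, and $\hat\F=\F$. For increasing $g$, formula (\ref{tilde}) becomes
\[ \tilde g(a,s)=\Bigl(g(a),\ \lambda\Bigl(s,\ \log\frac{g(a+\phi(s))-g(a)}{\phi(s)}\Bigr)\Bigr), \]
where the quotient is read as $g'(a)$ for $s\leq0$. Theorem \ref{absorption} says that
\[ \F\oplus\F\ \sim\ \F\oplus\eps^1 \]
for every transversely oriented structure of codimension one. The logarithm of the difference quotient extends the cochain $\log g'$, out of which the Godbillon--Vey cocycle is built in \cite{CM}.
\end{num}

\begin{num}{\bf The cancellation. }\rm
The proof of Theorem \ref{vanishing} has a simple picture in this case. Let a group act on $\R$ with support in $(0,1)$, and let it act by $g\times g$ on the triangle $0\leq a\leq b\leq1$. Near the two short sides it acts by $\mathrm{id}\times g$ and $g\times\mathrm{id}$, so each of them carries the stabilized class $x$. After flattening, the hypotenuse carries $x$ as well. The triangle is the relation $x+x=x$.
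\end{num}

\section{Relations to secondary classes}\label{secondary}

Let $s(q)$ be the least integer $n\geq q$ such that $\BG{q}\to\BG{n}$ is zero on all homotopy groups. Theorem \ref{vanishing} says that $s(q)$ exists and is at most $q(q+3)/2$. We compare this with what the characteristic classes give.

\begin{num}{\bf The predicted value. }\rm
The secondary classes of $\BG{n}$ come from the cohomology of
\[ W_n=\Lambda(h_1,\dots,h_n)\otimes\R[c_1,\dots,c_n]/(\mbox{weight}>n),\qquad dh_i=c_i, \]
where $c_i$ has weight $i$. In positive degrees, Vey's basis \cite{Go} consists of classes $h_{i_1}\cdots h_{i_t}c_J$ with $i_1<\dots<i_t$, in which the weight $|J|$ of $c_J$ satisfies $i_1+|J|>n$. Stabilization corresponds to the projection $W_n\to W_q$, which kills such a class if $i_1>q$ or $|J|>q$. So all of them are killed when $n\geq2q$. On the other hand, $h_qc_q$ survives for $n=2q-1$. The predicted value of $s(q)$ is therefore $2q$.
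\end{num}

\begin{num}{\bf Lower bounds. }\rm
One extra direction is enough in codimension one, but not in general. The failure is detected by a Whitehead square. That argument is not new: it goes back to \cite{SW} and underlies Hurder's construction of rigid classes \cite{Hu2}. We include it because it is short.
\end{num}

\begin{prop}
We have $s(1)=2$. If $q=4k-2$ with $k\geq2$, then $s(q)\geq q+2$.
\end{prop}

{\it Proof:} Thurston showed that $\pi_3(\BG{1})\neq0$ \cite{Th1}. With Theorem \ref{vanishing}, this gives $s(1)=2$.

Now let $q=4k-2\geq2k+1$. There is a vector bundle of rank $q$ on $S^{4k}$ with $p_k\neq0$. Since $\pi_{4k-1}(\BG{q})=0$, it lifts to an element $\iota\in\pi_{4k}(B\Gamma_q)$. The group $\pi_{8k-1}(BO(q))$ is finite, so the Whitehead product $[d\iota,\iota]$ comes from $\pi_{8k-1}(\BG{q})$ for some integer $d>0$.

If this class died in $\BG{q+1}$, the pair $(d\iota,\iota)$ would extend to a map $S^{4k}\times S^{4k}\to B\Gamma_{q+1}$. Then $p_k^2\neq0$ in degree $8k>2(q+1)$, contradicting Bott's vanishing theorem \cite{Bo}. \ \ $\Box$

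\section{Relations to foliations and diffeomorphism groups}

Finally, we translate Theorem \ref{vanishing} into statements about genuine foliations and about discrete groups. Let $\tau$ be the foliation by points of the torus $T^m$, with its standard framing. Since $\BG{m}$ is $m$-connected, $\tau\sim\eps^m$.

\begin{num}{\bf Foliations of spheres. }\rm
Two foliations of a closed manifold $M$ are concordant if they are the boundary values of a foliation of $M\times[0,1]$ transverse to the boundary. By Thurston's theorem \cite{Th3}, in codimension at least two this happens exactly when there is a concordance between their Haefliger structures along which the inclusions of the normal bundles in $TM$ are homotopic.
\end{num}

\begin{cor}\label{spheres}
Let $\F_0$ and $\F_1$ be foliations of codimension $q$ of a sphere $S^n$, with homotopic tangent plane fields. Then the foliations $\F_0\times\tau$ and $\F_1\times\tau$ of $S^n\times T^m$ are concordant. For $q=1$ the torus is a circle.
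\end{cor}

{\it Proof:} The homotopy of plane fields identifies the normal bundles, so $\F_0$ and $\F_1$ define two lifts to $B\Gamma_q$ of one map $S^n\to BO(q)$. We may assume that the lifts agree outside a disc. They then differ by an element of $\pi_n(\BG{q})$. By Theorem \ref{vanishing}, the lifts $\F_0\oplus\eps^m$ and $\F_1\oplus\eps^m$ are homotopic over $BO(N)$. Pull this homotopy back to $S^n\times T^m$, use $\tau\sim\eps^m$, and apply Thurston's theorem. \ \ $\Box$

\begin{num}{\bf Diffeomorphism groups. }\rm
Let $\Diff_c(M)$ be the group of compactly supported diffeomorphisms of $M$. Let $\BD(M)$ be the homotopy fiber of the map from the classifying space of the discrete group to that of the topological group.

If $M$ is parallelized and has dimension $n$, the universal foliation of $\BD(M)\times M$ is framed. It gives a map from $\BD(M)$ to the space of maps $M\to\BG{n}$ which agree, outside a compact set, with the classifying map of the foliation by points. The Mather--Thurston theorem \cite{Ma,Th2} states that this map is an isomorphism on integral homology.
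\end{num}

\begin{cor}\label{groups}
The homomorphism $g\mapsto g\times\mathrm{id}$ induces the zero map
\[ H_k\bigl(\BD(\R^q);\mathbb Z\bigr)\longrightarrow H_k\bigl(\BD(\R^q\times T^m);\mathbb Z\bigr) \]
for every $k>0$. In particular, the inclusion of discrete groups $\Diff_c(\R)\to\Diff_c(\R\times S^1)$ is zero on integral homology in every positive degree.
\end{cor}

{\it Proof:} The homomorphism replaces a foliation $\F$ by $\F\times\tau$. Deforming $\tau$ to $\eps^m$, we identify the corresponding map of mapping spaces, up to homotopy, with the composite
\[ \Omega^q\BG{q}\ \stackrel{\Omega^q\sigma}{\longrightarrow}\ \Omega^q\BG{N}\ \longrightarrow\ \mathrm{Map}(T^m,\Omega^q\BG{N}), \]
where the second arrow is the inclusion of the constant maps. The first arrow is null-homotopic by Theorem \ref{vanishing}, and the Mather--Thurston theorem gives the first assertion.

The topological group $\Diff_c(\R)$ is contractible, so $\BD(\R)$ is the classifying space of the discrete group. The map in the second assertion thus factors through the map in the first, with $q=m=1$. \ \ $\Box$

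\end{document}
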